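\documentclass{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\title[Convergence of congruence lattices]{A short proof of Benjamini--Schramm convergence for congruence lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\bs}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\sub}{\mathrm{Sub}}
\newcommand{\bH}{\mathbf H}
\newcommand{\tH}{\widetilde{\mathbf H}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fs}{\mathfrak s}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

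\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theostar}{Theorem}
\renewcommand*{\thetheostar}{\Alph{theostar}}

\begin{document}

\begin{abstract}
We give a short proof, without the trace formula, of the theorem of Fr\k{a}czyk, Hurtado and Raimbault that congruence arithmetic locally symmetric spaces converge to their universal cover in the sense of Benjamini and Schramm.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents


\section{Introduction}

Let $X$ be a symmetric space of noncompact type and $M=\Gamma\bs X$ a quotient of finite volume. The \emph{$R$-thin part} $M_{\le R}$ is the image of the set of $x\in X$ such that $d(x,\gamma x)\le 2R$ for some $\gamma\in\Gamma$ acting nontrivially on $X$. Following \cite{7Sam}, a sequence $M_n$ of such quotients \emph{Benjamini--Schramm converges} to $X$ if
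\begin{equation}\label{BS}
  \lim_{n\to\infty}\frac{\vol((M_n)_{\le R})}{\vol M_n}=0\qquad\text{for every } R>0.
\end{equation}
This was proved for congruence covers of a fixed manifold in \cite{7Sam}, for congruence lattices in higher rank by Levit \cite{Levit}, and for congruence hyperbolic orbifolds of dimensions $2$ and $3$ through the work of Fr\k{a}czyk and Raimbault \cite{Raimbault,Fraczyk,FraRaim}. The general case is due to Fr\k{a}czyk, Hurtado and Raimbault \cite[Theorem A]{FHR}, and the purpose of this paper is to give a simpler proof of it.

\begin{theostar}\label{main}
  Let $X$ be the symmetric space of a noncompact semisimple Lie group $G$. If $\Gamma_n\subset G$ are congruence arithmetic lattices, no two of which are conjugate, then the spaces $\Gamma_n\bs X$ satisfy \eqref{BS}.
\end{theostar}

The lattices may have torsion, they need not be uniform, and their trace fields are arbitrary. Arithmetic lattices are understood to be irreducible, that is, to come from an absolutely simple group over a number field (see \ref{ss:arith}). This convention is implicit in \cite{FHR}; without it the products $\Gamma\times\Gamma_n$ would be counterexamples.

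The proof in \cite{FHR} has three cases. Trace fields of unbounded degree are handled by \cite{FHRcomplexity}, which rests on Breuillard's height gap theorem, and subgroups of a fixed lattice by \cite[Theorem 1.12]{7Sam}. The third case, maximal lattices with trace fields of bounded degree, occupies most of that paper. It uses the adelic trace formula, Prasad's volume formula, Galois cohomology, bounds for class numbers and $L$-values, and estimates for orbital integrals by means of buildings. We use none of these. Apart from textbook material our only input is the strong approximation theorem of Weisfeiler and Nori, and it serves only for the congruence subgroups of a fixed lattice.

\subsection{The proof of Theorem \ref{main}}\label{ss:deduction}

From here until Section \ref{s:general} we assume that $G$ is connected, with trivial centre and no compact factor. Thus $G=\Aut(\fg)^\circ$, where $\fg$ is its Lie algebra. Section \ref{s:general} contains the routine passage to other groups. Limits of subgroups are taken in the Chabauty topology.

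We start from a form of Borel's density theorem which is known from \cite{7Sam,GelanderLevit}. It involves no arithmetic, and we include a proof.

\begin{theostar}\label{criterion}
  Let $\Gamma_n$ be lattices in $\Aut(\fg)$ such that \eqref{BS} fails for $\Gamma_n\bs X$. After passing to a subsequence and conjugating by elements of $G$, the groups $\Gamma_n\cap G$ converge to a subgroup whose Zariski closure in $G$ is normal and nontrivial.
\end{theostar}

The next two statements show that congruence lattices have no such limit unless they repeat.

\begin{theostar}\label{limits}
  Let $\Gamma_n\subset G$ be arithmetic lattices converging to a subgroup $\Lambda$ whose Zariski closure in $G$ is normal and nontrivial. Then there is a Zariski-dense subgroup $\Lambda_0$ of $G$ such that, for all large $n$, $\Gamma_n$ contains a conjugate of $\Lambda_0$.
\end{theostar}

\begin{theostar}\label{finiteness}
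  Let $\Lambda$ be a Zariski-dense subgroup of $G$.
  \begin{enumerate}
  \item There is a finite set of arithmetic lattices such that every arithmetic lattice containing $\Lambda$ is contained in one of them.
  \item Only finitely many congruence arithmetic lattices contain $\Lambda$.
  \end{enumerate}
\end{theostar}

Theorem \ref{main} follows at once. If \eqref{BS} fails then, by Theorems \ref{criterion} and \ref{limits}, infinitely many $\Gamma_n$ have a conjugate containing one fixed Zariski-dense subgroup. These conjugates are distinct congruence lattices, which contradicts Theorem \ref{finiteness}(2).

Using (1) in place of (2) proves \eqref{BS} for every sequence of arithmetic lattices in which no infinite subsequence can be conjugated into a single lattice. This covers pairwise non-conjugate maximal lattices, and in particular the main case \cite[Theorem E]{FHR}, without strong approximation.

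\subsection{Outline of the proofs and earlier work}

For Theorem \ref{limits} we look at the traces of a convergent sequence $\gamma_n\in\Gamma_n$. They are algebraic integers all of whose conjugates are bounded. Evaluating a single word shows that their degrees are bounded too, so they are eventually constant. Traces determine a Zariski-dense tuple up to conjugacy, at least locally, and the theorem follows. For Theorem \ref{finiteness}, integrality of traces confines all arithmetic lattices containing $\Lambda$ to one finitely generated $\ZZ$-module, and strong approximation bounds the level of the congruence ones.

The individual tools are not new. Proving \eqref{BS} by examining a limiting invariant random subgroup is the method of \cite{7Sam}. It was combined with Borel density and arithmetic information in \cite{Raimbault}, \cite{FraRaim} and \cite[Section 3]{FHR}, which are the closest predecessors of our argument. Our proof of Borel density is Furstenberg's \cite{Furstenberg}. The bound on the degree is the idea of Chen, Hurtado and Lee \cite{CHL}, who took the norm of the trace of one of Thom's almost laws \cite{Thom}; we need only its easiest case. The finiteness of bounded integral traces is a familiar tool for Fuchsian and Kleinian groups, see \cite{CLM} for a recent use. Studying a Zariski-dense group through its linear span and the trace form goes back at least to Vinberg \cite{Vinberg}. Our contribution is the observation that these tools reduce Theorem \ref{main} to Theorem \ref{finiteness}, so that no volume has to be estimated.

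Like the original proof, ours gives no rate in \eqref{BS}. It does not recover the quantitative statements for large degree \cite[Theorems C and D]{FHR}.

\subsection{Outline of the paper}

Section \ref{s:prelim} collects definitions and standard facts. Theorems \ref{criterion}, \ref{limits} and \ref{finiteness} are proved in Sections \ref{s:BS}, \ref{s:limits} and \ref{s:finite}, which are independent of each other.


\section{Algebraic groups and arithmetic lattices}\label{s:prelim}

\subsection{Semisimple groups}

We give $G$ and $\Aut(\fg)$ the Zariski topology of the real vector space $\End(\fg)$. The closed normal subgroups of $G$ are the products of its simple factors.

\begin{lemma}\label{traceform}
  Let $\mathfrak m$ be a real semisimple Lie algebra. The form $\tr(xy)$ is nondegenerate on the linear span of $\Aut(\mathfrak m)^\circ$ in $\End(\mathfrak m)$.
\end{lemma}

\begin{proof}
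  The group, and hence its span, is stable under transposition for the inner product given by a Cartan involution. We have $\tr(xx^t)>0$ for $x\ne0$.
\end{proof}

\begin{lemma}\label{fingen}
  Every Zariski-dense subgroup $\Lambda\subset G$ has a finitely generated subgroup which is Zariski dense in $G$.
\end{lemma}

\begin{proof}
  Choose a finitely generated subgroup whose Zariski closure has maximal dimension, and let $J$ be the identity component of this closure. Adding generators does not change $J$. Hence $J$ is normalised by $\Lambda$, and so by $G$, and the image of $\Lambda$ in $G/J$ is a torsion group. Torsion subgroups of $\mathrm{GL}_m(\CC)$ are virtually abelian by the Jordan--Schur theorem. As this image is Zariski dense in the connected semisimple group $G/J$, we get $J=G$.
\end{proof}

\subsection{Arithmetic lattices}\label{ss:arith}

By a \emph{form} of $\fg$ we mean a finite-dimensional simple $\QQ$-Lie subalgebra $\fh\subset\fg$ such that the map $\fh_\RR=\fh\otimes_\QQ\RR\to\fg$ is onto and its kernel $\fc$ is a compact Lie algebra. Then $\fh_\RR=\fg\oplus\fc$, and we decompose into simple ideals
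\[
  \fg_\CC=\fs_1\oplus\dots\oplus\fs_r,\qquad \fc_\CC=\fs_{r+1}\oplus\dots\oplus\fs_d.
\]
Since $\fh$ is simple, $\Aut(\CC)$ permutes $\fs_1,\dots,\fs_d$ transitively. Their common dimension $N$ and the number $r$ depend only on $G$. We call $d$ the \emph{degree} of $\fh$.

Let $\bH$ be the connected adjoint $\QQ$-group with Lie algebra $\fh$. If $g\in G$ preserves $\fh$, the automorphism of $\fh_\CC$ that it induces is inner on $\fs_1$, and so on every $\fs_i$ by transitivity. The stabiliser of $\fh$ in $G$ is thereby identified with a subgroup of finite index in $\bH(\QQ)$.

A \emph{$\ZZ$-lattice} $L\subset\fh$ is the $\ZZ$-span of a $\QQ$-basis. By the theorem of Borel and Harish-Chandra \cite[Chapter 4]{PlaRap}, its stabiliser $G_L$ is a finitely generated lattice in $G$. An \emph{arithmetic lattice} with form $\fh$ is a subgroup of $G$ commensurable with some, hence every, $G_L$. This is the usual definition: $\bH=\mathrm{Res}_{k/\QQ}\mathbf G$ for an absolutely simple group $\mathbf G$ over the trace field $k$, and $d=[k:\QQ]$.

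Let $\pi\colon\tH\to\bH$ be the simply connected cover, with a $\QQ$-embedding $\tH\subset\mathrm{SL}_m$. Put $\Delta=\tH(\ZZ)$ and let $\Delta(q)$ be the kernel of reduction modulo $q$. The group $\pi(\Delta)$ lies in $G$ because $\tH(\RR)$ is connected, and it is commensurable with $G_L$ \cite[Theorem 4.1]{PlaRap}. An arithmetic lattice with form $\fh$ is \emph{congruence} if it contains some $\pi(\Delta(q))$; this does not depend on the embedding. Lattices defined by congruence conditions in the adjoint group, as in \cite[Section 2.5]{FHR}, have this property, since $\pi$ is continuous on finite adelic points.

\begin{lemma}\label{form}
  Let $\Lambda$ be a Zariski-dense subgroup of $G$ preserving a form $\fh$. Then $\Lambda$ is Zariski dense in $\bH$. Moreover $\Lambda$ determines $\fh$: if $\QQ[\Lambda]$ is its $\QQ$-span in $\End(\fg)$, then
  \begin{equation}\label{recover}
    \fh=\{Y\in\fg:\ \ad Y\in\QQ[\Lambda]\}.
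  \end{equation}
\end{lemma}

\begin{proof}
  The Zariski closure of $\Lambda$ in $\bH$ is a $\QQ$-group. Let $\fl\subset\fh$ be its Lie algebra. The projection $\fl_\RR\to\fg$ is onto, so it has a section by Levi's theorem. The $\fc$-component of this section is zero, because $\fc$ is compact and $\fg$ has no compact factor. Thus $\fl_\CC$ contains $\fs_1$, hence every $\fs_i$, and $\fl=\fh$.

  It follows that the span of $\Lambda$ in $\End(\fh)$ contains the tangent space $\ad\fh$ of $\bH$. Since $\fh$ spans $\fg$ over $\RR$, this gives the inclusion $\subset$ in \eqref{recover}. Conversely, if $\ad Y\in\QQ[\Lambda]$ then $\ad Y$ restricts to a derivation of $\fh$. So it agrees with $\ad Y'$ for some $Y'\in\fh$, on $\fh$ and therefore on $\fg$. Hence $Y=Y'$.
\end{proof}

\begin{corollary}\label{rational}
  An arithmetic lattice $\Gamma$ with form $\fh$ preserves a $\ZZ$-lattice in $\fh$. In particular $\Gamma\subset\bH(\QQ)$.
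\end{corollary}

\begin{proof}
  Take a normal subgroup $\Lambda$ of finite index in $\Gamma$ contained in $G_L$. It is Zariski dense by Borel's density theorem for lattices, so $\Gamma$ preserves $\fh$ by \eqref{recover}. It then preserves the sum of the finitely many $\ZZ$-lattices $\gamma L$, $\gamma\in\Gamma$.
\end{proof}

\subsection{Traces}

We write
\[
  \tau_i(g)=\tr\bigl((1-g)|_{\fs_i}\bigr).
\]
For $i\le r$ this is a polynomial function on $G$, independent of any form. For $i>r$ it is defined for $g\in\bH(\QQ)$.

\begin{lemma}\label{traces}
  Let $\Gamma$ be an arithmetic lattice and $\gamma\in\Gamma$. The numbers $\tau_1(\gamma),\dots,\tau_d(\gamma)$ are algebraic integers, permuted transitively by $\Aut(\CC)$. For $i>r$ the group $\Gamma$ acts unitarily on $\fs_i$, so that $|\tau_i(\gamma)|\le2N$.
\end{lemma}

\begin{proof}
  By Corollary \ref{rational}, $\gamma$ is given by an integer matrix in a basis of $\fh$. So its eigenvalues are algebraic integers and it commutes with the action of $\Aut(\CC)$ on $\fh_\CC$. It also preserves the Killing form of $\fc$, which is definite.
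\end{proof}


\section{Benjamini--Schramm convergence}\label{s:BS}

In this section we prove Theorem \ref{criterion}. Condition \eqref{BS} does not depend on the invariant metric on $X$, so we use the Killing metric. The group $\Aut(\fg)$ then acts on $X$ faithfully, properly and by isometries.

\subsection{Invariant random subgroups}

Let $\sub$ be the Chabauty space of closed subgroups of $\Aut(\fg)$. It is compact and metrisable. We have $\Lambda_n\to\Lambda$ when every element of $\Lambda$ is the limit of a sequence $\lambda_n\in\Lambda_n$, and every accumulation point of any sequence $\lambda_n\in\Lambda_n$ lies in $\Lambda$.

\begin{lemma}\label{density}
  Let $\mu$ be a probability measure on $\sub$ invariant under conjugation by $G$. Then $G$ normalises the Zariski closure of $\mu$-almost every subgroup.
\end{lemma}

\begin{proof}
  Let $P_j$ be the space of polynomials of degree at most $j$ on $\End(\fg)$, on which $G$ acts by conjugation. Let $I_j(\Lambda)$ be the subspace of those vanishing on $\Lambda$. It suffices to show for each $j$ that $I_j(\Lambda)$ is almost surely $G$-invariant.

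  The set of pairs $(\Lambda,f)$ with $f\in I_j(\Lambda)$ is closed. Hence $\dim I_j$ is upper semicontinuous and $I_j$ is continuous on each of its level sets, so $I_j$ is a Borel map. The law of the top exterior power of $I_j(\Lambda)$ is then a $G$-invariant probability measure $\nu$ on the projective space of $\bigwedge P_j$.

  Let $u\in G$ be unipotent. For $v\in\bigwedge P_j$ the vector $u^nv$ is a polynomial in $n$, so every forward orbit of $u$ in projective space converges. A recurrent point is therefore fixed. By Poincar\'e recurrence $u$ fixes $\nu$-almost every point, hence every point of the support of $\nu$. Since $G$ has no compact factor it is generated by unipotents, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{criterion}}

Let $\mu_n$ be the law of $g^{-1}\Gamma_ng$, where $g$ is distributed according to the invariant probability measure on $(\Gamma_n\cap G)\bs G$. Fix $o\in X$ and an $R>0$ for which \eqref{BS} fails, and put $D=\{g\in\Aut(\fg): d(o,go)\le2R\}$. The ratio in \eqref{BS} is the $\mu_n$-measure of the set
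\[
  Q=\{\Lambda\in\sub:\ \Lambda\cap D\ne\{1\}\}.
\]
This set is closed. Indeed, take a symmetric open neighbourhood $V$ of $1$ which contains no nontrivial subgroup and satisfies $V^2\subset D$. Every element of $V\setminus\{1\}$ has a power in $V^2\setminus V$, so $Q$ consists of the subgroups meeting the compact set $D\setminus V$.

Pass to a subsequence along which $\mu_n(Q)\ge\delta>0$ and $\mu_n$ converges weakly to a measure $\mu$. Then $\mu$ is $G$-invariant and $\mu(Q)\ge\delta$. By Lemma \ref{density}, the support of $\mu$ contains a nontrivial subgroup $\Lambda$ whose Zariski closure $Z$ is normalised by $G$. Each neighbourhood of $\Lambda$ has positive $\mu_n$-measure for large $n$, so suitable $G$-conjugates of the $\Gamma_n$ converge to $\Lambda$. If the $\Gamma_n$ lie in $G$ we are done.

In general, the intersections of these conjugates with $G$ converge to $\Lambda\cap G$, since $G$ is open and closed. The normal subgroup $Z\cap G$ of $G$ contains $[G,Z]$, which is nontrivial because $G$ has trivial centraliser in $\Aut(\fg)$. The Zariski closure of $\Lambda\cap G$ in $G$ has finite index in the connected group $Z\cap G$, so the two are equal. \qed


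\section{Limits of arithmetic lattices}\label{s:limits}

In this section we prove Theorem \ref{limits}. Let $\Gamma_n\to\Lambda$ be as in its statement and let $d_n$ be the degree of the form of $\Gamma_n$.

\subsection{Almost laws}

The following lemma is due to Thom \cite{Thom} and, according to \cite{CHL}, has also been attributed to Lindenstrauss. We recall the proof.

\begin{lemma}\label{almostlaw}
  For every $\eps>0$ there is a word $w\ne1$ in the free group $F=\langle x,y\rangle$ such that $\|w(a,b)-1\|\le\eps$ in operator norm for all $a,b\in\mathrm U(N)$.
\end{lemma}

\begin{proof}
  For $u\in F$ let $\ell(u)$ be the function $2\|u(a,b)-1\|$ on $\mathrm U(N)^2$. It is at most $4$ and is unchanged by conjugating $u$. Given $u,v\ne1$, choose a conjugate $v'$ of $v$ which does not commute with $u$. This is possible because the centraliser of $u$ is cyclic and $F$ has no nontrivial cyclic normal subgroup. Put $u*v=[u,v']\ne1$. The identity $st-ts=(s-1)(t-1)-(t-1)(s-1)$ gives
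  \[
    \ell(u*v)\le\ell(u)\,\ell(v).
  \]
  Cover $\mathrm U(N)$ by $q$ sets of diameter at most $1/4$. Two of $1,a,\dots,a^q$ lie in the same set, so at each point $(a,b)$ we have $\ell(x^j)\le1/2$ for some $1\le j\le q$. Let $v_j=x^j*\dots*x^j$ with $m$ factors, and then $w=v_1*\dots*v_q$, each bracketed from the left. We get $\ell(w)\le\prod_j\ell(v_j)\le4^{q-1}2^{-m}$ everywhere, and we take $m$ large.
\end{proof}

\subsection{The degrees are bounded}\label{ss:degree}

Fix $w$ as in Lemma \ref{almostlaw} with $\eps=1/(2N)$. The Zariski closure of $\Lambda$ contains a simple factor of $G$, and we number the ideals so that this factor acts nontrivially on $\fs_1$. The image of $\Lambda$ is then Zariski dense in the complex group $S=\Aut(\fs_1)^\circ$.

A maximal compact subgroup of $S$ contains $\mathrm{SU}(2)$ or $\mathrm{SO}(3)$, hence a free group of rank two. On its generators $w$ takes a unitary value other than $1$, whose trace is not $N$. So $\tau_1\circ w$ does not vanish identically on $S\times S$, and there are $a,b\in\Lambda$ with
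\[
  \tau_1(w(a,b))\ne0.
\]
Choose $a_n,b_n\in\Gamma_n$ tending to $a,b$ and put $w_n=w(a_n,b_n)$. For large $n$ we have $\tau_1(w_n)\ne0$, so by Lemma \ref{traces} the product of all the $\tau_i(w_n)$ is a nonzero integer. The factors with $i\le r$ converge, so they are bounded by some $c$. The others have modulus at most $1/2$ by the choice of $w$. Thus
\begin{equation}\label{norm}
  1\le\prod_{i=1}^{d_n}|\tau_i(w_n)|\le c^r\,2^{r-d_n},
\end{equation}
and $d_n$ is bounded.

\subsection{The traces are eventually constant}

\begin{lemma}\label{constant}
  If $\gamma_n\in\Gamma_n$ and $\gamma_n\to\lambda$, then for large $n$ we have $\tau_i(\gamma_n)=\tau_i(\lambda)$ for all $i\le r$. In particular $\gamma_n$ and $\lambda$ then have the same trace on $\fg$.
\end{lemma}

\begin{proof}
  By Lemma \ref{traces} and \ref{ss:degree}, the polynomials $\prod_{i\le d_n}(T-\tau_i(\gamma_n))$ have integer coefficients, bounded roots and bounded degree. There are finitely many such polynomials, so each convergent sequence $\tau_i(\gamma_n)$, $i\le r$, takes finitely many values.
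\end{proof}

Applying this to $w_n$ and using \eqref{norm}, we find that $\tau_i(w(a,b))\ne0$ for every $i\le r$. So $\Lambda$ projects nontrivially to every simple factor of $G$. Its Zariski closure is normal, and therefore $\Lambda$ is Zariski dense in $G$.

\subsection{Proof of Theorem \ref{limits}}

Let $A\subset\End(\fg)$ be the real algebra spanned by $G$. By Zariski density and Lemma \ref{fingen} there are $\lambda_1,\dots,\lambda_s\in\Lambda$ which span $A$ and generate a Zariski-dense subgroup $\Lambda_0$. Choose $\gamma_{j,n}\in\Gamma_n$ tending to $\lambda_j$. For large $n$ these also span $A$, and by Lemma \ref{constant}
\[
  \tr(\gamma_{i,n}\gamma_{j,n})=\tr(\lambda_i\lambda_j),\qquad
  \tr(\gamma_{i,n}\gamma_{j,n}\gamma_{l,n})=\tr(\lambda_i\lambda_j\lambda_l)
\]
for all $i,j,l$. The trace form on $A$ is nondegenerate by Lemma \ref{traceform}, so the first equalities show that the two spanning families satisfy the same linear relations. Hence there is a linear bijection $\phi_n$ of $A$ with $\phi_n(\lambda_j)=\gamma_{j,n}$. For $x,y,z\in A$ the two sets of equalities give
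\[
  \tr\bigl(\phi_n(xy)\phi_n(z)\bigr)=\tr(xyz)=\tr\bigl(\phi_n(x)\phi_n(y)\phi_n(z)\bigr),
\]
so $\phi_n$ is an algebra automorphism. In particular $\phi_n(\Lambda_0)\subset\Gamma_n$.

Since $\phi_n$ is linear and $\Lambda_0$ is Zariski dense, $\phi_n$ maps $G$ into $\Aut(\fg)$. As $G$ is connected, $\phi_n$ restricts to an automorphism of $G$. These automorphisms tend to the identity, and the inner automorphisms of a connected semisimple group form an open subgroup. So for large $n$ the subgroup $\phi_n(\Lambda_0)$ of $\Gamma_n$ is conjugate to $\Lambda_0$. \qed


\section{Lattices containing a Zariski-dense subgroup}\label{s:finite}

In this section we prove Theorem \ref{finiteness}. By Lemma \ref{fingen} we may assume that $\Lambda$ is finitely generated, and we may assume that some arithmetic lattice contains it. By Corollary \ref{rational} and Lemma \ref{form}, all arithmetic lattices containing $\Lambda$ have the same form $\fh$, they lie in $\bH(\QQ)$, and $\Lambda$ is Zariski dense in $\bH$.

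\subsection{Arithmetic lattices}\label{ss:maximal}

Let $B$ be the $\QQ$-span of $\Lambda$ in $\End(\fh)$. By Zariski density $B$ contains $\bH(\QQ)$, and $B\otimes\RR$ is the span of $\Aut(\fh_\RR)^\circ$. So the form $\tr_\fh(xy)$ is nondegenerate on $B$, by Lemma \ref{traceform}. Choose a basis $\lambda_1,\dots,\lambda_s$ of $B$ inside $\Lambda$. The set
\[
  E=\{x\in B:\ \tr_\fh(x\lambda_j)\in\ZZ\text{ for all } j\}
\]
is the $\ZZ$-span of the dual basis.

Let $\Gamma\supset\Lambda$ be an arithmetic lattice. Its elements have integer traces on $\fh$ by Corollary \ref{rational}, so $\Gamma\subset E$. Fix a $\ZZ$-lattice $L_0\subset\fh$, independent of $\Gamma$, and put $L=\sum_{\gamma\in\Gamma}\gamma L_0$. Then
\[
  L_0\subset L\subset \sum_{x\in E}xL_0.
\]
The right-hand side is finitely generated, so it contains $L_0$ with finite index. This leaves finitely many possibilities for $L$. Since $\Gamma\subset G_L$, part (1) is proved.

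\subsection{Congruence lattices}

We use the strong approximation theorem of Weisfeiler \cite{Weisfeiler} and Nori \cite[\S5]{Nori}; see also \cite{MVW} and the exposition in \cite[Theorem 5.1]{Nikolov}.

\begin{theorem}\label{SA}
  Let $\tH\subset\mathrm{SL}_m$ be a connected, simply connected, almost $\QQ$-simple group. If a finitely generated subgroup of $\tH(\ZZ)$ is Zariski dense in $\tH$, then its closure in $\prod_p\tH(\ZZ_p)$ is open.
\end{theorem}

In the notation of \ref{ss:arith}, put $\Theta=\Delta\cap\pi^{-1}(\Lambda)$. The group $\pi(\Theta)=\Lambda\cap\pi(\Delta)$ has finite index in $\Lambda$ and $\pi$ is an isogeny, so $\Theta$ is finitely generated and Zariski dense in $\tH$. By Theorem \ref{SA} its closure contains $\Delta(q_0)$ for some $q_0$. This means that
\[
  \Delta(q_0)\subset\Theta\,\Delta(q)\qquad\text{for every } q\ge1.
\]
A congruence lattice $\Gamma\supset\Lambda$ contains $\pi(\Theta)$ and some $\pi(\Delta(q))$. Therefore
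\[
  \pi(\Delta(q_0))\subset\Gamma\subset G_L
\]
for one of the finitely many $L$ found in \ref{ss:maximal}. The two outer groups are commensurable, so there are finitely many groups between them. This proves part (2). \qed


\section{General semisimple groups}\label{s:general}

It remains to prove Theorem \ref{main} for a noncompact semisimple group $G'$ which may have a centre, compact factors or several components. As usual $G'$ has finitely many components and its identity component $G'_0$ has finite centre. Write the adjoint group of $G'_0$ as $G\times C$, with $G=\Aut(\fg)^\circ$ as before and $C$ compact.

Let $\Gamma'\subset G'$ be a congruence arithmetic lattice. The image $\Gamma''$ of $\Gamma'\cap G'_0$ in $G\times C$ then satisfies the definitions of \ref{ss:arith}, read with $G\times C$ in place of $G$. Lemma \ref{form} and Corollary \ref{rational} remain valid for $G\times C$: density in $\bH$ follows from density of the projection to $G$, and the rest of their proofs uses nothing else. So $\Gamma''\subset\bH(\QQ)$, and $\Gamma''$ is the graph of a homomorphism $\Gamma\to C$, where $\Gamma\subset G$ is a congruence lattice and the homomorphism is induced by a surjection $\fc\to\operatorname{Lie}(C)$.

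Let $\widehat\Gamma$ be the image of $\Gamma'$ in $\Aut(\fg)$, so that $\Gamma'\bs X=\widehat\Gamma\bs X$. The lattice $\widehat\Gamma\cap G$ contains $\Gamma$ and is therefore congruence. It determines the conjugacy class of $\Gamma'$ up to finitely many possibilities, because each of the following steps involves a finite choice.
\begin{itemize}
\item The group $\Gamma$ has index at most $[G':G'_0]$ in the finitely generated group $\widehat\Gamma\cap G$.
\item It determines $\fh$, and there are finitely many surjections $\fc\to\operatorname{Lie}(C)$ up to conjugation by $C$. Such a surjection determines $\Gamma''$.
\item The group $\Gamma'\cap G'_0$ has index at most $|Z(G'_0)|$ in the preimage of $\Gamma''$, which is finitely generated.
\item The group $\Gamma'$ lies between $\Gamma'\cap G'_0$ and its normaliser. The normaliser is discrete because $\Gamma''$ is Zariski dense, so it contains the lattice $\Gamma'\cap G'_0$ with finite index.
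\end{itemize}

Now suppose that \eqref{BS} fails for a sequence of congruence arithmetic lattices $\Gamma_n'\subset G'$. Apply Theorem \ref{criterion} to the $\widehat\Gamma_n$, and then Theorems \ref{limits} and \ref{finiteness} as in \ref{ss:deduction}. We find that infinitely many of the lattices $\widehat\Gamma_n\cap G$ are conjugate to each other. The same is then true of the $\Gamma'_n$, which completes the proof of Theorem \ref{main}. \qed


\end{document}
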